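\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[1]

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\QQ}{\mathcal{Q}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Liouville equations without a mass bound]{Singular Liouville equations\\ without a bound on the mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the problem
$$-\Delta v=\la V(x)\prod_j|x-p_j|^{2\al_j}e^v\ \hbox{ in }\Om,\qquad v=0\ \hbox{ on }\partial\Om,$$
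in an arbitrary smooth bounded planar domain, without the customary assumption that the total mass is bounded. We prove that solutions with diverging mass concentrate on a finite graph made of trajectories of a quadratic differential. When $\log V$ is harmonic, quantized sources leave no trace in the limit, and the mass is a priori bounded if and only if $\Om$ is simply connected and at most one $\al_j$ is not an integer. In general the mass is at most $(\CC+o(1))\log\frac1\la$, where $\CC$ is a minimal capacity. We show that this constant is attained in classes of domains of every connectivity.
\end{abstract}

\maketitle

\section{Introduction}

Liouville equations with singular sources describe conformal metrics with conical points, vortices in planar flows and self-dual solutions of several gauge theories (\cite{Tar}, \cite{Tro}).

Let $\Om\subset\R^2$ be a smooth bounded domain, let $p_1,\dots,p_\ell\in\Om$ be distinct points ($\ell=0$ is allowed), let $\al_j>0$, and let $V\in C^\infty(\overline\Om)$ be positive. For $\la>0$ we consider solutions $v\in C^2(\overline\Om)$ of
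\begin{equation}\label{eq}
\left\{\begin{aligned}&-\Delta v=\la W(x)e^v&&\hbox{in }\Om,\\ &\ v=0&&\hbox{on }\partial\Om,\end{aligned}\right.
\qquad W(x)=V(x)\prod_{j=1}^\ell|x-p_j|^{2\al_j}.
\end{equation}
The Dirichlet problem for $\Delta u+\la e^u=4\pi\sum\al_j\delta_{p_j}$ takes this form with $\log V$ harmonic. The source $p_j$ is called \emph{quantized} if $\al_j\in\N$. The \emph{mass} of a solution is
$$M(v)=\la\int_\Om We^v\,dx.$$

The blow-up theory for \eqref{eq} rests on the hypothesis
\begin{equation}\label{bound}
M(v_k)\le C.
\end{equation}
Under it, an unbounded sequence concentrates at finitely many points, with mass $8\pi$ at a regular point and $8\pi(1+\al_j)$ at $p_j$ (\cite{BT}, \cite{BM}, \cite{LS}, \cite{MW}, \cite{NS}). At a quantized source the blow-up may be non-simple (\cite{KL}). D'Aprile, Wei and Zhang (\cite{DWZ}, \cite{DWZh}) have recently related blow-up at such a source to the second and higher derivatives of $V$, again under \eqref{bound}.

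Much less is known about \eqref{bound} itself. Battaglia \cite{Bat} proved that it always holds in a simply connected domain with a single source. With several sources it has to be assumed, even when all of them are quantized, which is the case of interest in vortex theory; see the discussion in \cite{DWZn}. In multiply connected domains it fails, since there are solutions with any number of bubbles (\cite{DKM}). Sequences with diverging mass form the third alternative in the theorem of Nagasaki and Suzuki \cite{NS}, which says only that they tend to infinity everywhere. Their shape is known for radial solutions in an annulus (\cite{GG}). For $W=1$ in a doubly connected domain, Kowalczyk, Pistoia and Vaira \cite{KPV} constructed one such sequence, which concentrates on a closed curve; see also \cite{Sou}. We are not aware of any description of general sequences with diverging mass.

In this paper we determine when \eqref{bound} is automatic and what happens when it fails. The answers depend on the arithmetic of the $\al_j$. We say that $p_j$ is \emph{transparent} if
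\begin{equation}\label{transp}
\al_j=N\in\N\quad\hbox{and}\quad\Delta\log V(x)=O(|x-p_j|^{N-1})\ \hbox{ as }x\to p_j.
\end{equation}
The remaining sources are called \emph{anchors}, and their set is denoted by $A$. A source with $\al_j=1$ is transparent for every $V$. If $\log V$ is harmonic, every quantized source is transparent.

\begin{thm}\label{th1}
Assume that every quantized source is transparent. Then the masses of all solutions of \eqref{eq}, for all $\la>0$, have a common bound if and only if
\begin{equation}\label{cond}
\Om\hbox{ is simply connected and at most one }\al_j\hbox{ is not an integer.}
\end{equation}
If \eqref{cond} fails, there are $\la_k\to0$ and solutions $v_k$ such that $M(v_k)/\log\frac1{\la_k}$ has a finite positive limit.
\end{thm}

The next two theorems hold for every $V$. Write $z=x_1+{\rm i}x_2$. Let $\UU$ be the set of functions $U\in C(\overline\Om)\cap H^1_0(\Om)$ such that $-\Delta U$ is a probability measure with compact support in $\Om$, and
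$$q:=-4(\partial_zU)^2$$
agrees almost everywhere with a meromorphic function whose poles are simple and lie in $A$. The \emph{trajectories} of $q$ are the curves along which $q\,dz^2>0$. We also set
$$\QQ=\Big\{n+\sum_{j\in I}\al_j\ :\ n\in\Z,\ I\subset\{1,\dots,\ell\}\Big\}.$$

\begin{thm}\label{th2}
Let $v_k$ solve \eqref{eq} with $\la=\la_k$, and suppose that $M_k=M(v_k)\to\infty$. Then $\la_k\to0$ and, along a subsequence, the following hold.
\begin{enumerate}
\item[(i)] $v_k/M_k\to U$ in $W^{1,s}(\Om)$ for all $s<2$, where $U\in\UU$.
\item[(ii)] $U$ is the distance to $\partial\Om$ in the metric $|q|^{1/2}|dz|$. There is a finite compact graph $\Gamma\subset\Om$, made of trajectories of $q$, such that
$$M_k^{-1}\la_kWe^{v_k}\,dx\rightharpoonup2|q|^{1/2}\,d\mathcal H^1|_\Gamma.$$
\item[(iii)] $\max U\le\liminf M_k^{-1}\log\frac1{\la_k}$. If the inequality is strict, then $\dist(M_k,8\pi\QQ)\to0$.
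\end{enumerate}
\end{thm}

Thus the set $\UU$ of possible limits sees only the conformal structure of $\Om$ and the position of the anchors.

We now turn to the size of the mass. Let $\partial_0\Om,\dots,\partial_n\Om$ be the components of $\partial\Om$. A \emph{collar} of $\partial_i\Om$ is a doubly connected open set $R_i\subset\Om\setminus A$ having $\partial_i\Om$ as a boundary component. If $R_i$ is conformal to $\{r_1<|x|<r_2\}$, its capacity is $\capa R_i=2\pi/\log(r_2/r_1)$. Define
$$\CC=\inf\Big\{\sum_{i=0}^n\capa R_i\ :\ R_0,\dots,R_n\hbox{ are pairwise disjoint collars}\Big\}.$$
Clearly $\CC=0$ if $\Om$ is simply connected and $\#A\le1$. In all other cases $\CC>0$, and the infimum is attained by collars whose complement in $\Om$ is a connected graph $\Gamma_*$ (Lemma \ref{extremal}). We denote by $U_*\in\UU$ the Green equilibrium potential of $\Gamma_*$, with unit mass.

\begin{thm}\label{th3}
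If $\CC=0$, the masses of all solutions of \eqref{eq} have a common bound. If $\CC>0$, every sequence of solutions with $\la_k\to0$ satisfies
\begin{equation}\label{log}
M(v_k)\le(\CC+o(1))\log\frac1{\la_k},
\end{equation}
and equality in \eqref{log} implies $v_k/M(v_k)\to U_*$. A sequence with equality exists in each of the following cases:
\begin{enumerate}
\item[(a)] $\Om$ is doubly connected and $A=\emptyset$;
\item[(b)] $\Om$ is simply connected and $A$ consists of two non-quantized sources;
\item[(c)] $\Om$ is multiply connected, $\ell=0$, and $\Gamma_*$ has no bridge, that is, no edge whose removal disconnects it.
\end{enumerate}
In cases {\rm(a)} and {\rm(b)}, $v_k/M(v_k)\to U_*$ for every sequence with diverging mass.
\end{thm}

\begin{rmk}
In case (a), $\Gamma_*$ is the curve found in \cite{KPV}, which is therefore the only possible concentration set. In case (b), $\Gamma_*$ is the hyperbolic geodesic segment between the two anchors. Every connected planar graph without bridges, with vertices of degree at least three, occurs in case (c): attach a flat cylinder of a fixed height along each face and uniformize. In particular there are solutions which concentrate on graphs with triple junctions.
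\end{rmk}

\begin{rmk}
We leave three questions open: whether every element of $\UU$ is a limit of solutions, whether $\CC$ is attained outside cases (a)--(c), and whether a quantized source violating \eqref{transp} can really produce a pole of $q$.
\end{rmk}

The proof of Theorem \ref{th2} starts from the stress-energy tensor of $v_k$, which becomes meromorphic after division by $M_k^2$. The same mechanism governs limiting vorticities in the Ginzburg--Landau model (\cite{SS}) and the zeros of Stieltjes polynomials (\cite{MR}). The tensor may acquire a simple pole at each source, and the main point is to exclude this at transparent ones. For $N=1$, a Pohozaev identity with a singular multiplier was found in \cite[Proposition 2.2]{DWZ}. We use a family of $N+1$ such identities. They are tied together by the classical algebraic condition for a Fuchsian equation to have no logarithmic solutions, whose relevance to Liouville equations is known from \cite{CLW}. This condition forces the residue to vanish. The bound \eqref{log} then follows from a length-area argument.

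The existence of solutions with large mass is known in multiply connected domains, and for two non-quantized sources it is what the degree formula of Chen and Lin \cite{CL} predicts. We give a direct min-max proof, because we need to control the critical level. It builds on the barycenter methods of \cite{BDM}, \cite{BaM}, \cite{CM}, \cite{DJLW} and \cite{Dja}. The additional ingredient is to cut $\Om$ into thin strips orthogonal to $\Gamma_*$, which yields a lower bound for the level that is sharp as the mass diverges.

Section 2 contains the a priori analysis: the Pohozaev identities, the proof of Theorem \ref{th2} and the capacity bound. Section 3 contains the construction and completes the proofs of Theorems \ref{th1} and \ref{th3}.

\medskip
\noindent{\bf NOTATION}: The letters $C,c$ stand for positive constants which do not depend on $\la$ or on the solution. Subscripts $z,\bar z$ denote complex derivatives, and $\|v\|=\|\nabla v\|_{L^2(\Om)}$.

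\section{Proof of the Theorems, Part I: Solutions with Diverging Mass}

\subsection{Pohozaev-type identities}
Take a point of $\Om$ as the origin, and let $B\Subset\Om$ be a disc centered there whose closure contains no other source. Let $\al=\al_j$ if the origin is $p_j$, and $\al=0$ if it is not a source. On $\overline B$ write
$$W=|z|^{2\al}e^{h+g},$$
with $g$ smooth and $h$ chosen as follows. If the origin is a transparent source of order $N$, then $h$ is the Taylor polynomial of degree $N$ of $\log(W/|z|^{2N})$. It is harmonic by \eqref{transp}, and
\begin{equation}\label{flat}
|\nabla g(z)|\le C|z|^N.
\end{equation}
In all other cases $h=0$. Given a solution $v$, put
$$f=\la We^v,\qquad u=v+h,\qquad S=2\al u_z+z(u_z^2-2u_{zz}).$$

\begin{prop}\label{poho}
There is a holomorphic function $S^\circ=\sum s_n^\circ z^n$ in $B$ such that
\begin{equation}\label{cauchy}
S(z)=S^\circ(z)+\frac1{2\pi}\int_B\frac{\zeta\,g_\zeta(\zeta)f(\zeta)}{z-\zeta}\,dA(\zeta).
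\end{equation}
Suppose that the origin is a transparent source of order $N$, and set
$$s_n=\frac{\partial_z^nS(0)}{n!},\qquad c_n=e^{u(0)/2}\,\frac{\partial_z^n(e^{-u/2})(0)}{n!}.$$
Then, for $0\le n\le N$,
\begin{gather}
s_n=s_n^\circ-\frac1{2\pi}\int_B\zeta^{-n}g_\zeta f\,dA=s_n^\circ+O(M(v)),\label{poho1}\\
4(n+1)(n-N)\,c_{n+1}=\sum_{i=0}^ns_i\,c_{n-i}.\label{poho2}
\end{gather}
\end{prop}

\begin{proof}
In $B\setminus\{0\}$ we have $u_{z\bar z}=-f/4$ and $f_z=f(\al/z+g_z+u_z)$. Hence
$$S_{\bar z}=-\frac\al2f+\frac z2(f_z-fu_z)=\frac12\,zg_zf.$$
Since $S$ is continuous, this holds in $B$ in the sense of distributions, and \eqref{cauchy} follows.

At a transparent source $W$ is smooth, and so are $u$ and $S$. Taylor's formula gives
$$s_n=\lim_{r\to0}\frac1{2\pi{\rm i}}\oint_{|z|=r}\frac{S\,dz}{z^{n+1}}.$$
The same contour integral with $(z-\zeta)^{-1}$ in place of $S$ equals $-\zeta^{-n-1}$ if $|\zeta|>r$, and $0$ if $|\zeta|<r$. Thus \eqref{poho1} follows from \eqref{cauchy} and \eqref{flat}.

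Finally, $\psi=e^{-u/2}$ satisfies $4z\psi_{zz}-4N\psi_z=S\psi$. Applying $\partial_z^n$ at the origin we obtain \eqref{poho2}.
\end{proof}

\subsection{The limit of a sequence with diverging mass}
We begin at the boundary.

\begin{lemma}\label{bdry}
There is a neighborhood of $\partial\Om$ in which $\la We^v\le CM(v)$ for every solution of \eqref{eq}.
\end{lemma}

\begin{proof}
This is the moving plane argument of \cite{FLN}, in the form used in \cite{MW}. Let $B_r(y_0)$ be a small exterior disc tangent to $\partial\Om$ at $x_0$. The inversion $x\mapsto y$ in its boundary maps $\Om$ to a subdomain of the disc which is strictly convex near $x_0$. It transforms \eqref{eq} into the same problem with weight $\widetilde W(y)=r^4|y-y_0|^{-4}W(x(y))$.

If $e$ is a unit vector and $(y-y_0)\cdot e>r/2$, then $\partial_e\log\widetilde W\le-2/r+C$. This is negative once $r$ is fixed small enough. The moving plane method then shows that, in a fixed neighborhood of $x_0$, the transformed solution increases along a fixed cone of inward directions.

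Therefore, for every $x$ close to $\partial\Om$, there is a set $I_x\subset\Om$ with $|I_x|\ge c$ on which $v\ge v(x)$ and $W\ge c$. Integrating $\la We^v$ over $I_x$ gives the claim.
\end{proof}

From now on $v_k$ is as in Theorem \ref{th2}. Put
$$U_k=v_k/M_k,\qquad \mu_k=-\Delta U_k,\qquad \Lambda_k=\log(1/\la_k).$$
The $\mu_k$ are probability measures. Along a subsequence, $\mu_k\rightharpoonup\mu$ and $U_k\to U$ in $W^{1,s}_0(\Om)$ for all $s<2$, with $-\Delta U=\mu$. By Lemma \ref{bdry} and elliptic estimates, $\mu(\Om)=1$ and $U_k\to U$ in $C^1$ near $\partial\Om$. By Hopf's lemma, $\nabla U\ne0$ near $\partial\Om$.

\begin{prop}\label{mero}
The function $q=-4U_z^2$ is meromorphic in $\Om$, and its poles are simple and lie in $A$.
\end{prop}

\begin{proof}
Apply Proposition \ref{poho} to $v_k$. The integral term in \eqref{cauchy} is $O(M_k)$ in $L^1(B)$. The weak $(1,1)$ Calder\'on--Zygmund estimate bounds $D^2v_k$ by $CM_k$ in $L^{1,\infty}(B)$, so that $\int_B|D^2v_k|^{1/2}\le CM_k^{1/2}$. Since $\nabla U_k\to\nabla U$ in $L^1$, we obtain
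$$\int_B\big|M_k^{-2}S_k^\circ-zU_z^2\big|^{1/2}dx\to0.$$
The square root of the modulus of a holomorphic function is subharmonic. Hence $M_k^{-2}S_k^\circ$ is a Cauchy sequence for locally uniform convergence, and $zU_z^2$ is holomorphic in $B$. As the center of $B$ is arbitrary, $q$ is holomorphic away from the sources and has at most simple poles there.

Now let the origin be a transparent source of order $N$, and let $\omega$ be the value of $zU_z^2$ at $0$. By \eqref{poho1},
$$M_k^{-2}s_0\to\omega,\qquad s_i=O(M_k^2)\quad\hbox{for }1\le i\le N.$$
Since $c_0=1$, induction in \eqref{poho2} shows that $M_k^{-2n}c_n\to b_n$ for $0\le n\le N$, where
$$b_0=1,\qquad b_{n+1}=\frac{\omega\,b_n}{4(n+1)(n-N)}\quad\hbox{for }n<N.$$
For $n=N$ the left side of \eqref{poho2} vanishes. Dividing that identity by $M_k^{2N+2}$ we get $\omega b_N=0$. Since $b_N$ is a nonzero multiple of $\omega^N$, it follows that $\omega=0$. So $q$ has no pole at the origin.
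\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}, parts {\rm(i)} and {\rm(ii)}]
We have $|\nabla U|=|q|^{1/2}\in L^s(\Om)$ for $s<4$. Hence $U\in C(\overline\Om)\cap H_0^1(\Om)$, and $\mu$ has no atoms. The function $q$ has finitely many zeros, because it has none near $\partial\Om$.

Away from the zeros and poles, choose a local conformal coordinate $\zeta=\xi+{\rm i}\eta$ with $q\,dz^2=d\zeta^2$. Then $-4U_\zeta^2=1$, that is, $U_\xi=0$ and $U_\eta=\pm1$ almost everywhere. In a coordinate rectangle $U$ is therefore a function of $\eta$ alone, and it is concave because $U$ is superharmonic. So either $U$ is affine and $\mu=0$ there, or
$$U={\rm const}-|\eta-\eta_0|\quad\hbox{and}\quad\mu=2\,d\xi\hbox{ on }\{\eta=\eta_0\}.$$
Near $\partial\Om$ only the first case occurs, since $U$ is $C^1$ there. Thus $\Gamma=\operatorname{supp}\mu$ is compact and $U\in\UU$.

A zero of order $n$, or a pole with $n=-1$, has a neighborhood made of $n+2$ rectangles $\{|\xi|<\e,\ 0\le\eta<\e\}$ glued along the halves of their bases. The interior of each rectangle contains at most one segment of $\Gamma$. In a smaller neighborhood, $\Gamma$ thus consists of some of the $n+2$ trajectories issuing from the point. Hence $\Gamma$ is a finite graph and $\mu=2|q|^{1/2}\mathcal H^1|_\Gamma$.

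Let $d$ be the distance to $\partial\Om$ in the metric $|q|^{1/2}|dz|$. Then $d\in C(\overline\Om)\cap H_0^1(\Om)$, $U\le d$, and $|\nabla d|\le|\nabla U|$ almost everywhere. Consequently
$$\|d-U\|^2=\|d\|^2-\|U\|^2-2\int(d-U)\,d\mu\le0,$$
and $U=d$. This last argument applies to every element of $\UU$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}, part {\rm(iii)}]
If $0<t<\max U$, then for large $k$ we have $U_k>t$ and $W\ge c$ on a set of measure at least $c$. So $M_k\ge c\la_ke^{tM_k}$. This gives the inequality in (iii), and also $\la_k\to0$.

Suppose that the inequality is strict, and fix $\max U<t'<t''<\liminf\Lambda_k/M_k$. The measure of $\{U_k>t'\}$ tends to zero and $\nabla U_k$ is bounded in $L^{3/2}$, so $\int_{\{U_k>t'\}}|\nabla U_k|\to0$. By the coarea formula and Sard's theorem, there are regular values $t_k\in(t',t'')$ such that $\{U_k=t_k\}$ avoids the sources and has total length $o(1)$.

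Each component of this level set is a short Jordan curve, so it bounds a Jordan domain $D\subset\Om$ containing at most one source. By superharmonicity $U_k>t_k$ in $D$. Hence these domains are disjoint, and $U_k\le t_k$ outside them. Put $w=\log(\la_kWe^{v_k})$. Outside the domains $D$ and on their boundaries,
\begin{equation}\label{small}
e^w\le Ce^{t''M_k-\Lambda_k}\to0.
\end{equation}

Fix one domain $D$, and let $m_D=\int_De^w$. Let $p$ be the source in $D$ and $\al$ its order; if there is none, let $p$ be any point of $D$ and $\al=0$. On $\overline D\setminus\{p\}$ consider the unitary connection $d-(X\,dz-X^*d\bar z)$ associated with the Liouville equation, where
$$X=\begin{pmatrix}-w_z/4&e^{w/2}/\sqrt8\\0&w_z/4\end{pmatrix}.$$
Its curvature is bounded independently of $k$, because
$$X_{\bar z}+(X^*)_z-[X,X^*]=\tfrac18(\Delta w+e^w)\diag(-1,1)=\tfrac18\Delta\log V\,\diag(-1,1).$$
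For a unitary connection, the holonomies along the two boundary curves of an annulus are conjugate up to an error bounded by the integral of the norm of the curvature.

Along a positively oriented Jordan curve $\gamma$, the holonomy of our connection is
$$\diag(e^{-{\rm i}\chi},e^{{\rm i}\chi})+O\Big(\int_\gamma e^{w/2}\Big),\qquad\chi=\frac14\int_\gamma\partial_\nu w.$$
On circles shrinking to $p$ we have $\chi\to\pi\al$, and the error tends to zero. On $\partial D$ we have $\chi=\pi\al-m_D/4+O(|D|)$, and the error is $O(|\partial D|)$ by \eqref{small}. Comparing eigenvalues, we find
$$\dist\big(m_D,\ 8\pi\Z+\{0,8\pi\al\}\big)\le C(|D|+|\partial D|).$$
The right sides add up to $o(1)$, and by \eqref{small} the mass outside the domains $D$ is $o(1)$. Therefore $\dist(M_k,8\pi\QQ)\to0$.
\end{proof}

\subsection{The capacity bound}
We use two classical facts on quadratic differentials.
\begin{enumerate}
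\item[(Q1)] A closed trajectory of a holomorphic quadratic differential $q$ on a Riemann surface minimizes the length $\int|q|^{1/2}|dz|$ in its free homotopy class (\cite[\S17]{Str}).
\item[(Q2)] On a compact surface with finitely many punctures, take disjoint Jordan curves which are pairwise non-homotopic and not homotopic to a point or a puncture. There is a unique integrable holomorphic quadratic differential with closed trajectories whose cylinders have these homotopy types and prescribed positive heights (\cite{HM}, \cite[Theorem 21.1]{Str}).
\end{enumerate}

\begin{lemma}\label{extremal}
Every $U\in\UU$ satisfies
\begin{equation}\label{la}
1\le\CC\,\|U\|^2\le\CC\max U.
\end{equation}
Suppose that $\Om$ is multiply connected or $\#A\ge2$. Then $\CC>0$, and there is exactly one $U_*\in\UU$ with $\|U_*\|^2=H:=1/\CC$. In the metric of its differential $q_*$, the domain $\Om$ consists of flat collars of height $H$, glued along the connected graph $\Gamma_*=\{U_*=H\}$, which has total length $1/2$. In cases {\rm(a)} and {\rm(b)} of Theorem \ref{th3}, $\UU=\{U_*\}$.
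\end{lemma}

\begin{proof}
Let $U\in\UU$ and $l_i=\int_{\partial_i\Om}|\nabla U|$, so that $\sum l_i=1$. The level curves of $U$ near $\partial_i\Om$ are closed trajectories of length $l_i$. Let $R_i$ be disjoint collars, and let $\omega_i$ be the harmonic function in $R_i$ with boundary values $0$ and $1$. By (Q1) on $\Om\setminus A$, each level curve of $\omega_i$ has $q$-length at least $l_i$. The coarea formula gives
\begin{equation}\label{cs}
1\le\sum_i\int_{R_i}|\nabla U||\nabla\omega_i|\,dx\le\|U\|\Big(\sum_i\capa R_i\Big)^{1/2}.
\end{equation}
Since $\|U\|^2=\int U\,d(-\Delta U)\le\max U$, this proves \eqref{la}.

Now let $\Om$ be multiply connected or $\#A\ge2$. In case (a), regard $\Om$ as a flat cylinder and cut it into two equal halves. Otherwise, apply (Q2) to the double of $\Om$, punctured at $A$ and at its mirror image, with the curves $\partial_i\Om$ and with equal heights. By uniqueness the differential is symmetric, so the $\partial_i\Om$ are the middle circles of its cylinders.

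In either case we obtain a differential $q_*$, with at most simple poles in $A$, which divides $\Om$ into flat collars of a common height $H$. We scale it so that their circumferences add up to $1$. Their complement $\Gamma_*$ is a graph of length $1/2$, which is connected because $\Om$ retracts onto it.

Let $U_*$ be the height function on each collar. It is harmonic where it is less than its maximum $H$, hence superharmonic, and so $U_*\in\UU$. Moreover $\|U_*\|^2=H$, and the capacities of the collars add up to $1/H$. By \eqref{la}, $\CC=1/H$.

If $U\in\UU$ and $\|U\|^2=H$, then equality holds in \eqref{cs} for these collars. Hence $|q|=|q_*|$, and $U=U_*$ because both are the distance to the boundary.

In cases (a) and (b), the differential of any $U\in\UU$ is real along $\partial\Om$ and extends to the double. It is then holomorphic on a torus, or has at most four prescribed simple poles on a sphere. Such differentials form a one-dimensional space. So $|q|$ is a multiple of $|q_*|$, and the normalization of the mass gives $U=U_*$.
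\end{proof}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th3}, Part I: the a priori bounds]
Let $M_k\to\infty$. By Theorem \ref{th2} and \eqref{la}, along a subsequence,
\begin{equation}\label{chain}
1\le\CC\,\|U\|^2,\qquad\|U\|^2\le\max U\le\liminf\frac{\Lambda_k}{M_k}.
\end{equation}
This is impossible if $\CC=0$. We have thus proved the first assertion of Theorem \ref{th3}, and with it the sufficiency of \eqref{cond} in Theorem \ref{th1}.

If $\CC>0$, then \eqref{chain} gives \eqref{log}. If moreover $M_k/\Lambda_k\to\CC$, then $\|U\|^2=1/\CC$, so $U=U_*$. The last assertion of Theorem \ref{th3} follows from Lemma \ref{extremal}.
\end{proof}

\section{Proof of the Theorems, Part II: Construction of Solutions with Large Mass}

The solutions of \eqref{eq} with mass $\rho$ are the critical points of
$$J_\rho(v)=\frac12\|v\|^2-\rho\log\int_\Om We^v\,dx,\qquad v\in H^1_0(\Om),$$
with $\la=\rho/\int_\Om We^v$. We shall bound $J_\rho$ from below on the functions whose mass is shared in prescribed proportions among certain subdomains. We then link this set with a sphere of test functions.

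\subsection{Cuts and cells}
A \emph{cut} is a smooth simple arc which joins two points of $\partial\Om$, or a source to a point of $\partial\Om$, and meets $\partial\Om$ transversally. We consider finite families of cuts which are disjoint except for common endpoints at sources. They divide $\Om$ into \emph{cells} $S_0,\dots,S_{K-1}$, each of which has a boundary arc on $\partial\Om$. Two configurations will be used.

\smallskip
\noindent{\bf Configuration I.} No cut ends at a source. There are Jordan curves $\gamma_1,\dots,\gamma_r\subset\Om$ which avoid the sources and cross the cuts transversally. The cells are $S_0$ and, for each $i$, a further $2n_i$ cells which we call the cells of $\gamma_i$. The curve $\gamma_i$ runs through its own cells consecutively, once each. Apart from these, it meets only $S_0$ and cells of $\gamma_1,\dots,\gamma_{i-1}$. We set
$$n_0=0,\qquad\tau=n_1+\dots+n_r.$$

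\noindent{\bf Configuration II.} The domain is simply connected and $\al_1,\al_2\notin\N$. Write
$$\beta_j=1+\al_j=n_j+\theta_j,\qquad n_j\in\N,\quad0<\theta_j<1\quad(j=1,2).$$
A simple arc $\gamma_0$ joins $p_1$ to $p_2$ and avoids the other sources. It is crossed once, transversally, by each of $n_0\ge1$ cuts. From $p_j$ issue $2n_j+1$ further cuts, which do not meet $\gamma_0$ again.

In a small disc $B_{2\delta}(p_j)$, these cuts and $\gamma_0$ are radii, and the cuts make equal angles. The disc meets no other cut or source. We let $r=2$ and $\gamma_j=\partial B_\delta(p_j)$.

The first cell along $\gamma_0$ is $S_0$, and the next $n_0$ are the cells of $\gamma_0$. The remaining $2n_j$ sectors at $p_j$ are the cells of $\gamma_j$. We set
$$\tau=n_1+n_2+\max\big\{k+\epsilon_1\theta_1+\epsilon_2\theta_2\ :\ k\in\Z,\ \epsilon_j\in\{0,1\},\ 2k+\epsilon_1+\epsilon_2\le n_0\big\}.$$

In both configurations $K-1=n_0+2(n_1+\dots+n_r)$. Let $\mathcal T\subset\R^K$ be the simplex of probability vectors, and define the continuous map
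$$P:H_0^1(\Om)\to\mathcal T,\qquad P_i(v)=\frac{\int_{S_i}We^v}{\int_\Om We^v}.$$
If $\sigma_i>0$, $\rho=\sum\sigma_i$ and $P(v)=\sigma/\rho$, then
\begin{equation}\label{split}
J_\rho(v)\ge\sum_i\Big(\frac12\int_{S_i}|\nabla v|^2-\sigma_i\log\int_{S_i}We^v\Big)-\rho\log K.
\end{equation}

We recall the Moser--Trudinger inequality of Chang and Yang \cite{CY}. Let $Y$ be a bounded piecewise smooth planar domain, and let $\vartheta>0$ be the minimum of $\pi$ and of its interior angles. Then, for every $\e>0$,
\begin{equation}\label{cy}
\log\int_Ye^v\le\frac{1+\e}{8\vartheta}\int_Y|\nabla v|^2+\frac1{|Y|}\int_Yv+C_{Y,\e}\qquad\forall v\in H^1(Y).
\end{equation}

\begin{lemma}\label{mt}
Let $0<\sigma_i<4\pi$. If $S_i$ is a sector at $p_j$, assume also that $\sigma_i<8\pi\beta_j/(2n_j+1)$. Then the $i$-th term of the sum in \eqref{split} is bounded from below on $H_0^1(\Om)$.
\end{lemma}

\begin{proof}
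Prolong the cell and its cuts slightly beyond $\partial\Om$, and extend $v$ by zero. Cover $S_i$ by finitely many subdomains of the prolonged cell, all smooth except for one with a single corner at $p_j$. On the latter, the map $z\mapsto(z-p_j)^{\beta_j}$ removes the weight and turns the angle into $2\pi\beta_j/(2n_j+1)$.

Now apply \eqref{cy} on each piece. By Poincar\'e's inequality the mean values are at most $C\|\nabla v\|_{L^2(S_i)}$. They can be absorbed, since the inequalities on $\sigma_i$ are strict.
\end{proof}

\subsection{Test functions and the min-max scheme}
For $i\ge1$, the probability measures on $\gamma_i$ with at most $n_i$ atoms form a sphere of dimension $2n_i-1$. In Configuration II, the finitely supported probability measures on $\gamma_0$ with
$$2\,\#\{\hbox{interior atoms}\}+\#\{\hbox{atoms at endpoints}\}\le n_0$$
form a sphere of dimension $n_0-1$. Indeed, trigonometric and power moments identify these sets with the boundaries of convex bodies (\cite{KS}).

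Let $\Sigma$ be the join of these spheres, which is a sphere of dimension $K-2$. A point of $\Sigma$ is a family $\nu=(\nu_i)$ of total mass one, where $\nu_i$ is a nonnegative multiple of a measure on $\gamma_i$ of the above type.

On each $\gamma_i$ define a continuous map $\pi$ into $\mathcal T$ as follows. On a short arc around a crossing from $S_j$ to $S_{j'}$, it runs homeomorphically along the edge $[e_j,e_{j'}]$. Elsewhere it equals the vertex $e_j$ of the cell through which the curve is passing. We say that an atom $a$ \emph{charges} $S_j$ if $\pi_j(a)>0$, and we put
$$\Pi(\nu)=\sum_i\int\pi\,d\nu_i.$$
An atom charges at most two cells, and an endpoint of $\gamma_0$ charges one. So at most $K-1$ cells are charged, and $\Pi(\Sigma)\subset\partial\mathcal T$.

\begin{lemma}\label{degree}
The map $\Pi:\Sigma\to\partial\mathcal T$ has degree $\pm1$.
\end{lemma}

\begin{proof}
Suppose that $\Pi(\nu)=y$ lies in the open facet on which only $y_0$ vanishes. The $2n_r$ cells of $\gamma_r$ can be charged only by the at most $n_r$ atoms of $\nu_r$. These atoms must therefore charge them in consecutive pairs, and charge nothing else. The same then holds for $\gamma_{r-1},\dots,\gamma_1$ in turn.

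In Configuration II, the $n_0$ cells of $\gamma_0$ are left to $\nu_0$. They too are charged in consecutive pairs, except that the last one is charged by an atom at $p_2$ when $n_0$ is odd.

The positions and weights of all atoms are now determined by $y$, and depend continuously on it. Thus $\Pi$ is a homeomorphism over the open facet.
\end{proof}

\begin{lemma}\label{test}
For large $L$ there is a continuous map $\Phi_L:\Sigma\to H_0^1(\Om)$ such that, uniformly in $\nu$,
\begin{equation}\label{testest}
\frac12\|\Phi_L(\nu)\|^2\le8\pi\tau L+O(\sqrt L),\qquad\int_\Om We^{\Phi_L(\nu)}\ge ce^L.
\end{equation}
Moreover, for each $\nu$ there is a cell $S_i$ such that $\Pi_i(\nu)=0$ and $\Phi_L(\nu)=0$ on $S_i$.
\end{lemma}

\begin{proof}
The constants in this proof may depend on the configuration. We treat Configuration II. For $a\in\Om$ and $j=1,2$ define the depth
$$d_j(a)=\min\Big\{1,\ \frac{2\beta_j}L\log^+\frac\delta{|a-p_j|}\Big\}.$$
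Let $d=d_1+d_2$ and $s(a)=\min\{\delta,|a-p_1|,|a-p_2|\}$. For a small fixed $\kappa>0$ set
\begin{align*}
R_a(x)&=\sum_{j=1,2}\min\Big\{2Ld_j(a),\ 4\beta_j\log^+\frac\delta{|x-p_j|}\Big\},\\
T_a(x)&=\min\Big\{2L(1-d(a)),\ 4\log^+\frac{\kappa s(a)}{|x-a|}\Big\},
\end{align*}
with $T_a=0$ when $d(a)=1$. Given $\nu\in\Sigma$, put
$$D_j=\frac1{2L}\log^+\int e^{2Ld_j}\,d\nu_0\in[0,1].$$
Move $\nu_j$ radially to the circle $|a-p_j|=\delta e^{-LD_j/(2\beta_j)}$, on which the depth is $D_j$. Let $\tilde\nu$ be the sum of $\nu_0$ and of the two measures so obtained, and define
$$\Phi_L(\nu)=\log\int e^{R_a+T_a}\,d\tilde\nu(a).$$
This depends continuously on $\nu$.

\emph{The mass.} It suffices to check that $\int We^{R_a+T_a}\ge ce^L$ for each atom $a$. If $d(a)<1$, integrate over the disc of radius $\kappa s(a)e^{-L(1-d(a))/2}$ about $a$. If $d_j(a)=1$, integrate over the disc of radius $\delta e^{-L/(2\beta_j)}$ about $p_j$. On either disc $R_a+T_a\ge2L-C$, and the integral of $W$ is at least $ce^{-L}$.

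\emph{The energy.} Outside the discs $B_{\kappa s(a)}(a)$, the function $\Phi_L(\nu)$ equals $R=\log\int e^{R_a}d\tilde\nu$. This vanishes outside the discs $B_\delta(p_j)$. In $B_\delta(p_j)$ it is a function of $t=-\log|x-p_j|$, with $0\le R_t\le4\beta_j$ and $R\le2LD_j+\log3$. Hence
$$\frac12\int_{B_\delta(p_j)}|\nabla R|^2=\pi\int R_t^2\,dt\le8\pi\beta_jD_jL+C.$$
On the union of the discs $B_{\kappa s(a)}(a)$ we have $|\nabla\Phi_L(\nu)|\le\max_a|\nabla R_a|+\max_a|\nabla T_a|$. The first term is bounded in $L^2$ there, and $\frac12\|T_a\|^2=8\pi L(1-d(a))$. Altogether
$$\frac12\|\Phi_L(\nu)\|^2\le8\pi L\Big(n_1+n_2+\theta_1D_1+\theta_2D_2+\sum_{a\in\operatorname{supp}\nu_0}(1-d(a))\Big)+O(\sqrt L).$$
If $D_j>0$, then $D_j\le d_j(a)$ for the atom $a$ of $\nu_0$ closest to $p_j$, and we assign the term $\theta_jD_j$ to that atom. Then each interior atom of $\nu_0$ contributes at most $1$, and an atom at $p_j$ at most $\theta_j$. This proves \eqref{testest}.

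\emph{The empty cell.} Mark all the charged cells. If $\nu_0$ has an atom in $B_\delta(p_j)$, mark also the $2n_j$ cells of $\gamma_j$. In that case all the sectors at $p_j$ are marked, so the atoms of $\nu_j$ mark nothing further. If $\nu_0$ has no such atom, then $D_j=0$ and $\nu_j$ is not moved. Hence at most $K-1$ cells are marked. For small $\kappa$, the function $\Phi_L(\nu)$ vanishes on the unmarked ones.

In Configuration I the same proof applies with $d=0$, $s=1$, $R_a=0$ and $\tilde\nu=\sum\nu_i$.
\end{proof}

\begin{prop}\label{minmax}
Let $y$ be an interior point of $\mathcal T$, let $\rho_+>8\pi\tau$, and suppose that $J_{\rho_+}\ge-\Xi$ on $P^{-1}(y)$, where $\Xi\ge0$. Then for almost every $\rho\in(8\pi\tau,\rho_+)$ problem \eqref{eq} has, for some $\la$, a solution $v$ with
$$M(v)=\rho,\qquad J_\rho(v)\ge-\Xi.$$
\end{prop}

\begin{proof}
Fix $\rho_-\in(8\pi\tau,\rho_+)$ and let $\rho\in[\rho_-,\rho_+]$. Since $J_\rho/\rho$ is nonincreasing in $\rho$, we have $J_\rho\ge-\Xi$ on $P^{-1}(y)$. By \eqref{testest}, for $L$ large, $J_\rho\circ\Phi_L\le-\Xi-1$ for all such $\rho$.

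By Lemma \ref{test}, along the segment from $P(\Phi_L(\nu))$ to $\Pi(\nu)$ some coordinate is $O(e^{-L})$. So $P\circ\Phi_L$ is homotopic to $\Pi$ in $\mathcal T\setminus\{y\}$. By Lemma \ref{degree}, the image of every continuous extension $\Psi$ of $\Phi_L$ to the ball bounded by $\Sigma$ meets $P^{-1}(y)$. Therefore
$$c(\rho):=\inf_\Psi\max J_\rho\circ\Psi\ge-\Xi>\max J_\rho\circ\Phi_L.$$

The function $c(\rho)/\rho$ is nonincreasing. At each point where it is differentiable, Struwe's monotonicity argument (\cite{ST}, \cite{DJLW}) gives a bounded Palais--Smale sequence at level $c(\rho)$. Such a sequence is precompact by the Moser--Trudinger inequality, so $c(\rho)$ is a critical value.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}, Part II, and of Theorem \ref{th3} in cases {\rm(a)} and {\rm(b)}]
Suppose that \eqref{cond} fails, and let $m\in\N$.

If $\Om$ is multiply connected, join one hole to the outer boundary by $2m+1$ disjoint cuts, and let $\gamma_1$ be a curve parallel to the boundary of that hole. This is Configuration I with $\tau=m$. By \eqref{split}, Lemma \ref{mt} and Proposition \ref{minmax}, almost every $\rho$ with $\rho/8\pi\in(m,m+\frac12)$ is the mass of a solution.

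If $\Om$ is simply connected, we may assume $\al_1,\al_2\notin\N$ and $\theta_1\le\theta_2$, and we use Configuration II. There are $n_0-1$ cells which are not sectors. So the same argument produces almost every $\rho$ with
$$\tau<\frac\rho{8\pi}<n_1+n_2+\frac{n_0-1}2+\min\{\theta_1,\tfrac12\}+\min\{\theta_2,\tfrac12\}.$$
If $\theta_1<\frac12<\theta_2$, take $n_0=2m$. After subtracting $n_1+n_2+m$, this interval becomes
$$\big(\max\{0,\theta_1+\theta_2-1\},\ \theta_1\big).$$
Otherwise take $n_0=2m+1$, and it becomes
$$\big(\theta_2,\ \min\{1,\theta_1+\theta_2\}\big).$$
Both intervals are nonempty.

In every case there is a nonempty open interval $I$, independent of $m$, such that almost every $\rho\in8\pi(m+I)$ is the mass of a solution. The set $\QQ$ is finite modulo $\Z$. So we can choose solutions with $M_k\to\infty$ and $\dist(M_k,8\pi\QQ)\ge c>0$. Pass to a subsequence as in Theorem \ref{th2}. Part (iii) of that theorem, applied to further subsequences, gives
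\begin{equation}\label{sat}
\Lambda_k/M_k\to\max U\in(0,\infty).
\end{equation}
This completes the proof of Theorem \ref{th1}. In cases (a) and (b) we have $U=U_*$ by Lemma \ref{extremal}, so \eqref{sat} says that $M_k/\Lambda_k\to\CC$.
\end{proof}

\subsection{Estimate of the min-max level}
It remains to treat case (c). In view of case (a) we may assume that $\Om$ has at least two holes. Then $\Gamma_*$ has vertices, which are the zeros of $q_*$. In this subsection lengths are measured in the metric of $q_*$, and the constants do not depend on the large integer $m$.

Through each point of $\Gamma_*$ other than a vertex passes a cut of length $2H$ orthogonal to $\Gamma_*$. On an edge $e$ of length $l_e$, place such a cut at distance $1/m$ from each end. Divide the part between these two by further cuts into $K_e=4ml_e+O(1)$ equal pieces. We obtain one cell around each vertex, and $2m+O(1)$ flat strips
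$$(0,b)\times(-H,H),\qquad b=\frac{1+o(1)}{4m}.$$

A connected graph without bridges has an ear decomposition (\cite{Rob}). That is, it can be built from one vertex by successively adding paths whose two ends, possibly equal, lie in the part already built. Let $S_0$ be the cell of the initial vertex. Complete the $i$-th path to a Jordan curve $\gamma_i$ inside the part already built. By changing one number $K_e$ on each path by one if necessary, we can arrange that every path brings an even number of new cells. This is Configuration I, with $\tau=m+O(1)$ and $K=2\tau+1$.

Let $n_*$ be the number of vertices. Set $\sigma_i=4\pi$ on the strips and $\sigma_i=4\pi-2\pi/n_*$ on the vertex cells, so that
$$\rho_+:=\sum_i\sigma_i=8\pi\tau+2\pi.$$

\begin{lemma}\label{level}
On $P^{-1}(\sigma/\rho_+)$ we have $J_{\rho_+}\ge-\big(\frac H2+o(1)\big)\rho_+^2$ as $m\to\infty$.
\end{lemma}

\begin{proof}
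We estimate the terms of \eqref{split}. At distance at least $1/m$ from the vertices, the Euclidean area element is at most $Cm^2$ times that of $q_*$.

\emph{Strips.} On a strip $S$ write $v=\bar v(\eta)+\tilde v(\xi,\eta)$, where $\bar v$ is the average in $\xi\in(0,b)$. The two parts are orthogonal for the Dirichlet integral, and both vanish for $\eta=\pm H$.

Rescale the strip to width $\pi$, extend $\tilde v$ by zero, and reflect it evenly to the cylinder $(\R/2\pi\Z)\times\R$. For any $\eta_0$, the metric $\cosh^{-2}(\eta-\eta_0)(d\xi^2+d\eta^2)$ makes this cylinder the round sphere without its poles, and $\tilde v$ has mean zero on it. Onofri's inequality \cite{Ono} gives
$$\log\Big(\frac1{4\pi}\int_{\mathbb S^2}e^{\tilde v}\Big)\le\frac1{16\pi}\int_{\mathbb S^2}|\nabla\tilde v|^2=\frac1{8\pi}\int_S|\nabla\tilde v|^2.$$
We use this for $O(m)$ integer values of $\eta_0$. With $a=\max\bar v$, the result is
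$$4\pi\log\int_SWe^v\le4\pi a+\frac12\int_S|\nabla\tilde v|^2+C\log m.$$
On the other hand, $\frac12\int_S|\nabla\bar v|^2\ge ba^2/H\ge4\pi a-4\pi^2H/b$. So each strip contributes at least $-4\pi^2H/b-C\log m$ to \eqref{split}. All the strips together contribute at least
$$-(32\pi^2H+o(1))m^2=-\big(\tfrac H2+o(1)\big)\rho_+^2.$$

\emph{Vertex cells.} After multiplying lengths by $m$, the cell $S$ at a vertex of degree $n$ becomes the part $\{\eta<mH\}$ of a fixed surface. This surface is made of $n$ half-strips $(-1,1)\times[0,\infty)$ glued along the halves of their bases. Extend $v$ to it by zero.

Cover $S$ by $O(m)$ smooth subdomains of this surface. One is a fixed domain containing $\{\eta\le1\}$, on which we use a conformal coordinate centered at the vertex. The others are translates of a fixed domain along the half-strips. On each of them the Euclidean area element is bounded by a power of $m$ times the coordinate area element, and \eqref{cy} holds with $\vartheta=\pi$ and a uniform constant.

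Since $v=0$ for $\eta\ge mH$, the mean values of $v$ on these domains are at most $C\sqrt m\,\|\nabla v\|_{L^2(S)}$. As $\sigma_i$ is a fixed number less than $4\pi$, the cell contributes at least $-Cm$.

There are $n_*$ vertex cells, and $\rho_+\log K=o(m^2)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3} in case {\rm(c)}]
By Lemma \ref{level} and Proposition \ref{minmax}, there are solutions $v_k$ with $M_k\to\infty$, $\dist(M_k,8\pi\Z)\ge\pi$ and
\begin{equation}\label{low}
J_{M_k}(v_k)\ge-\big(\tfrac H2+o(1)\big)M_k^2.
\end{equation}
Along a subsequence, $U_k\to U\in\UU$ and \eqref{sat} holds. We must show that $U=U_*$.

We use the inequality of Brezis, Li and Shafrir \cite{BLS}, which requires no bound on the mass. If $V$ is positive and Lipschitz on a closed disc $B$, then every solution of $-\Delta u=Ve^u$ in $B$ satisfies
$$\sup_{\frac12B}u+\inf_Bu\le C(V,B).$$
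We apply it to $u=v_k-\Lambda_k$ on discs with $2B\subset\Om$. By superharmonicity and $L^1$ convergence, $\inf_BU_k\ge\inf_{2B}U-o(1)$. Together with \eqref{sat} this gives
$$\sup_{\frac12B}U_k\le2\max U-\inf_{2B}U+o(1).$$
The discs may be taken arbitrarily small, $U$ is uniformly continuous, and $U_k\to U$ uniformly near $\partial\Om$. Hence $\sup_\Om(U_k+U)\le2\max U+o(1)$. Integrating against $\mu_k$ we obtain
$$\int U_k\,d\mu_k\le2\max U-\|U\|^2+o(1).$$
Using \eqref{sat} once more,
$$\frac{J_{M_k}(v_k)}{M_k^2}=\frac12\int U_k\,d\mu_k-\frac{\Lambda_k+\log M_k}{M_k}\le-\frac12\|U\|^2+o(1).$$
Comparison with \eqref{low} yields $\|U\|^2\le H$. By Lemma \ref{extremal}, $U=U_*$, and \eqref{sat} becomes $M_k/\Lambda_k\to1/H=\CC$.
\end{proof}

\end{document}
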